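# Fake projective planes uniformized by Drinfeld's plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all discrete cocompact subgroups of $\mathrm{PGL}_3$ over a $p$-adic field, with or without torsion, for which the quotient of Drinfeld's plane is a fake projective plane. There are 43 conjugacy classes, over seven fields of residue characteristic 2, 3 or 5. Each quotient is a geometrically connected Shimura variety and is defined over its reflex field.

## 1. Introduction

Mumford [Mu] obtained the first fake projective plane by dividing Drinfeld's plane $\Omega$ over $\mathbb Q_2$ by a torsion-free lattice. Two more come from lattices of Cartwright, Mantero, Steger and Zappa [CMSZ], [IK]. Kato [Ka] identified Mumford's surface with a component of a Shimura variety. Kato and Ochiai [KO] did the same for the two CMSZ planes, by finding congruence conditions for their lattices. Their Shimura varieties have two components, defined over $\mathbb Q(\sqrt{-3},\sqrt5)$.

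A lattice with torsion may still act freely on $\Omega$. Allcock and Kato [AK] found a fourth plane in this way, again over $\mathbb Q_2$, and asked whether an odd prime can occur. Mendel and Vdovina [MV] have recently answered the analogous question for fake quadrics.

On the complex side there is the classification of Prasad and Yeung [PY], followed by the computer enumeration of Cartwright and Steger [CS]. Together with the uniformization theorem of Rapoport–Zink and Varshavsky, it readily gives further examples. It does not by itself say which $p$-adic lattices occur, since these are not known in advance to be congruence subgroups.

Our main result (Theorem 3.4) extends the theorem of [KO] to every $p$-adically uniformized fake projective plane, and lists them all. The numbers of conjugacy classes of lattices are as follows, and no other $p$-adic field occurs.

| $F$ | $\mathbb Q_2$ | $\mathbb Q_3$ | $\mathbb Q_5$ | $\mathbb Q_2(\sqrt5)$ | $\mathbb Q_2(\sqrt2)$ | $\mathbb Q_2(\sqrt{-1})$ | $\mathbb Q_3(\sqrt{-3})$ |
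|---|---|---|---|---|---|---|---|
| classes | 22 | 3 | 3 | 2 | 4 | 4 | 5 |

In particular, the question of Allcock and Kato has a positive answer exactly for $p=3$ and $p=5$. Each of the 43 surfaces is the whole of a Shimura variety, so it descends to the reflex field. For the CMSZ planes this field is $\mathbb Q(\sqrt{-15})$.

Section 2 classifies the lattices, and Section 3 constructs the Shimura varieties. We use the part of [PY] that concerns division algebras, but not the computations of [CS]. The last section is an appendix, which proves the congruence lemma needed in Section 2.

*Notation and conventions.* Throughout, $F$ is a finite extension of $\mathbb Q_p$, and $\Omega$ is the complement in $\mathbb P^2_F$ of the $F$-rational lines. The complex 2-ball is $\mathbb B$. A lattice is a discrete cocompact subgroup. A fake projective plane is a smooth projective surface of general type with $c_2=3$ whose geometric genus and irregularity vanish. We write $\mathbb A^v$ for the finite adeles of a number field away from a place $v$.

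## 2. The discrete groups

**2.1.** *Free actions.* Let $\Gamma\subset\mathrm{PGL}_3(F)$ be a lattice, and $\Gamma_0$ a torsion-free normal subgroup of finite index. By [Mu], $\Gamma_0\backslash\Omega$ is a smooth projective surface with ample canonical class, irregularity zero and $c_1^2=3c_2$. Hence $X_\Gamma=\Gamma\backslash\Omega$ is projective. Put
$$e(\Gamma)=c_2(\Gamma_0\backslash\Omega)/[\Gamma:\Gamma_0].$$

Call $\gamma\in\Gamma\setminus\{1\}$ *elliptic* if it fixes a point of $\Omega$. Such an element has finite order. Let $g$ be a lift of $\gamma$, and $f$ the minimal polynomial over $F$ of its eigenvalue at the fixed point. The kernel of $f(g)$ is a rational subspace containing that point, so $f(g)=0$. Thus the characteristic polynomial of $g$ is irreducible over $F$, and the fixed points of $\gamma$ are isolated.

It follows that $X_\Gamma$ is smooth only if $\Gamma$ acts freely. In that case $\chi(\mathcal O_{X_\Gamma})=e(\Gamma)/3$. We obtain:

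(2.1.1) $X_\Gamma$ is a fake projective plane if and only if $e(\Gamma)=3$ and $\Gamma$ has no elliptic element of prime order.

(2.1.2) If $e(\Gamma)=1$, then $\Gamma$ has an elliptic element of prime order.

**2.2.** *Unitary groups.* Let $\ell\subset F$ be a CM field whose real subfield $k$ is dense in $F$. This defines a place $v$ of $k$ that splits in $\ell$. Let $R\subset k$ be the ring of elements integral outside $v$, and $\mathcal O$ its integral closure in $\ell$.

Let $U$ be the unitary group of $\sum x_i\bar x_i$ on $\ell^3$, with centre $U_1$ and derived group $H$. Put $I=U/U_1$, so that $I(k)\subset\mathrm{PGL}_3(F)$. Since 3 is odd, $U(k)\to I(k)$ is onto. The determinant therefore gives
$$\delta:I(k)\to U_1(k)/U_1(k)^3,$$
whose kernel is the image of $H(k)$. The same holds over the completions of $k$.

Let $P=(P_w)_{w\ne v}$ be a coherent family of parahoric subgroups of the groups $H(k_w)$, and let $\bar P_w$ be the stabilizer of $P_w$ in $I(k_w)$. Put
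$$K_P=\prod\bar P_w,\qquad \Gamma^+=I(k)\cap K_P,\qquad \Lambda=\text{the image of }H(k)\cap\prod P_w .$$
Let $M_w=P_w/P_w^+$ be the reductive quotient, and $q$ the order of the residue field. A maximal $P_w$ has one of four types:

- hs: hyperspecial, with $M_w=\mathrm{SL}_3(q)$ or $\mathrm{SU}_3(q)$;
- un: $w$ is inert and $M_w=\mathrm U_2(q)$;
- sp, or: $w$ is ramified and $M_w=\mathrm{SL}_2(q)$ or $\mathrm{SO}_3(q)$, respectively.

We write iw for an Iwahori subgroup.

**2.3.** *The data.* In the following table, each $*$ stands for either sp or or. Places not mentioned have type hs.

| row | $\ell$ | $F$ | types | $n$ | classes |
|---|---|---|---|---|---|
| 1 | $\mathbb Q(\sqrt{-1})$ | $\mathbb Q_5$ | $*$ at 2 | 3 | 2 |
| | | | iw at 2 | 1 | 1 |
| 2 | $\mathbb Q(\sqrt{-2})$ | $\mathbb Q_3$ | $*$ at 2 | 3 | 2 |
| | | | iw at 2 | 1 | 1 |
| 3 | $\mathbb Q(\sqrt{-7})$ | $\mathbb Q_2$ | $*$ at 7 | 21 | 4 |
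| | | | $*$ at 7, un at 3 | 3 | 4 |
| | | | $*$ at 7, un at 5 | 1 | 2 |
| 4 | $\mathbb Q(\sqrt{-15})$ | $\mathbb Q_2$ | $*$ at 3, $*$ at 5 | 3 | 10 |
| 5 | $\mathbb Q(\sqrt{-23})$ | $\mathbb Q_2$ | $*$ at 23 | 1 | 2 |
| 6 | $\mathbb Q(\sqrt5,\sqrt{-3})$ | $\mathbb Q_2(\sqrt5)$ | $*$ at 3 | 9 | 2 |
| 7 | $\mathbb Q\big(\sqrt{-7+4\sqrt2}\,\big)$ | $\mathbb Q_2(\sqrt2)$ | $*$ at the ramified place over 17 | 3 | 2 |
| 8 | $\mathbb Q(\sqrt6,\sqrt{-3})$ | $\mathbb Q_3(\sqrt{-3})$ | all hs | 9 | 1 |
| | | | un over 2 | 3 | 3 |
| | | | iw over 2 | 1 | 1 |
| 9 | $\mathbb Q(\sqrt7,\sqrt{-1})$ | $\mathbb Q_2(\sqrt{-1})$ | all hs | 21 | 0 |
| | | | un at one of the two places over 3 | 3 | 4 |

The last column is established in Theorem 2.11.

**2.4. Proposition.** *(a) For each family in the table, $e(\Gamma^+)=3/n$.*

*(b) Suppose $X_\Gamma$ is a fake projective plane. Then, after conjugation, $\Gamma$ is an arithmetic subgroup of $I(k)$ for some $\ell\subset F$ in the table. It normalizes a coherent family, and every such family occurs in the table.*

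The proof, given in 3.2, does not use the rest of this section. The next lemma is proved in the Appendix.

**2.5. Lemma.** *Every subgroup of finite index in $H(R)$ contains a principal congruence subgroup.*

**2.6.** *Determinants.* From now on $(\ell,P)$ is in the table. The class number of $\ell$ is 1, except in rows 4 and 5, where it is 2 and 3. In row 5 a prime over 2 generates the class group. So the class number of $\mathcal O$ is prime to 3.

The group $\delta(\bar P_w)$ consists of the classes of local units. Let $\mathcal O^1$ be the group of units of $\mathcal O$ of norm one. Strong approximation for $H$ now gives
$$I(\mathbb A^v)=I(k)K_P,\qquad \delta:\Gamma^+/\Lambda\xrightarrow{\ \sim\ }\Delta:=\mathcal O^1/(\mathcal O^1)^3. \tag{2.6.1}$$
In particular, two families of the same types are conjugate under $I(k)$.

The group $\Delta$ has order 9 in rows 6 and 8, and order 3 otherwise. We use the following generators.

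- In rows 3 and 9, $u=(-3+\sqrt{-7})/4$. It satisfies $u^2+1=-\tfrac32u$.
- In row 4, $u=(1-t)/(1+t)$ with $t=\sqrt{-15}$. It satisfies $u\equiv1+t\pmod 3$.

**2.7. Lemma.** *Let $P_w$ be maximal, with $q\in\{3,7,9\}$ and residue characteristic $r$. Let $P_w^\circ$ be the inverse image of the subgroup $M^\circ\subset M_w$ generated by the $r$-elements. Let $\varphi:P_w^+\to\mathbb Z/r$ be a nonzero continuous homomorphism invariant under $P_w^\circ$. Then the type is* or, *$q=3$, and*
$$\varphi(1+\varpi X)=\pm(X_{11}-X_{22})$$
*in an orthonormal basis, where $\varpi$ is a skew uniformizer of $\ell_w$.*

*Proof.* The successive quotients of the Moy–Prasad filtration of $P_w^+$ repeat the following patterns:
$$\text{hs: }\mathrm{Lie}\,M_w;\qquad \text{un: }\mathbb F_{q^2}^2,\ \mathfrak{su}_2\oplus\mathbb F_q;\qquad \text{sp: }\mathbb F_q^2,\ \mathbb F_q,\ \mathbb F_q^2,\ \mathfrak{sl}_2;\qquad \text{or: }S,\ \mathfrak{so}_3 .$$
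Here $S$ is the space of symmetric matrices of trace zero. On the last quotient where it is nonzero, $\varphi$ induces an $M^\circ$-invariant functional that kills commutators.

Only $\mathbb F_q$ and $S$ can carry an invariant functional. Each $\mathbb F_q$ is covered by commutators of two-dimensional pieces, whose pairing is the skew part of the Hermitian form. Each $S$ after the first is spanned by $[S,\mathfrak{so}_3]$. So $\varphi$ factors through the first $S$.

This module is irreducible for $q=7$. For $r=3$, invariance under the tetrahedral group of signed permutation matrices makes $\varphi$ a function of $X_{11}-X_{22}$. For $q=9$, the group $M^\circ$ contains the octahedral group, which reverses the sign of $X_{11}-X_{22}$. ∎

We single out a place $w_0$ in three situations:

- $w_0=7$ in row 3 with $n=21$;
- $w_0$ is the place of type un in rows 3 and 9 with $n=3$;
- $w_0=3$ in row 4.

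Put $M=M_{w_0}$. At these places the residual group of scalars of norm one has order 2 or 4. So reduction extends to a homomorphism $\bar P_{w_0}\to M$. By strong approximation, $\Gamma^+\to\Delta\times M$ is onto. In all other cases we put $M=1$.

**2.8. Proposition.** *Let $\Gamma\subset\Gamma^+$ have index $n$, and suppose that it normalizes no family smaller than $P$. Then $\Gamma$ contains the kernel of $\Gamma^+\to\Delta\times M$.*

*Proof.* We may assume $n>1$. By Lemma 2.5, the action of $H(k)\cap\prod P_w$ on $\Gamma^+/\Gamma$ extends continuously to $\prod P_w$. The extension is compatible with conjugation by $\Gamma^+$. Hence the orbits of each of $P_w$, $P_w^\circ$ and $P_w^+$ have a common size, which divides $n$.

We first show that every $P_w^+$ acts trivially. If one does not, its residue characteristic $r$ divides $n$, and the table shows that Lemma 2.7 applies.

Suppose $n=9$ or $21$. Then $M^\circ$ is perfect and we are not in the exceptional case of Lemma 2.7, so $P_w^\circ$ is perfect. Moreover $M^\circ$ has no subgroup of index $n/r$. Therefore $P_w^+$ is transitive on each orbit of $P_w^\circ$. A primitive quotient of such an orbit has degree 3, 7 or 9, and the group acting on it has a nontrivial normal $r$-subgroup. That group is affine, hence solvable in these degrees. This contradicts perfectness.

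Suppose $n=3$. Then $P_w^\circ$ acts through $A_3$, so the action of $P_w^+$ is given by a character $\varphi$ as in Lemma 2.7. We are thus in row 4, with type or at 3. Choose $\gamma\in\Gamma^+$ congruent modulo 3 to $\mathrm{diag}(u,1,1)$ in the local orthonormal basis. Let $c\in P_3^\circ$ be a cyclic permutation matrix. Both $\gamma^4$ and $c$ act by even permutations, so their commutator acts trivially. But this commutator is $1+tX$, where $X$ is congruent to a permutation of $\mathrm{diag}(1,-1,0)$. So $\varphi$ does not vanish on it, a contradiction.

Thus $P_w$ acts through $M_w$, with orbits of size dividing $n$. We now go through the groups $M_w$.

- For $q\ge3$, the only proper subgroups of index at most 21 in $\mathrm{SL}_3(q)$ or $\mathrm{SU}_3(q)$ have index 13 for $q=3$, or index 21 for $q=4$. No place $w\ne v$ has $q=4$.
- The group $\mathrm{PSL}_2(q)$ has no subgroup of index 3 for $q\ge5$, and none of index 9 for $q=9$.

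So only $w_0$ and the places with $q=2$ can act nontrivially.

A place with $q=2$ occurs in rows 1, 2 and 8, and is then the only one that can act. In rows 1 and 2, $M_w\cong S_3$. In row 8 the global centre acts trivially, hence so does the local centre, and $M_w$ modulo this centre is $\mathbb F_3^2\rtimes Q_8$ or $S_3$. In each of these groups, a proper subgroup of odd index is a Borel subgroup. If $P_w$ acted nontrivially, its stabilizer of the base coset would be an Iwahori subgroup normalized by $\Gamma$. This was excluded. ∎

**2.9.** *The candidates.* It remains to list the subgroups of index $n$ in $\Delta\times M$. Let $\Gamma^{(2)}$ be the inverse image of the product of $\Delta$ with a Sylow 2-subgroup of $M$. Up to conjugacy in $\Gamma^+$, we obtain the following groups.

(a) If $n=1$, the group $\Gamma^+$.

(b) If $n=9$, or if $n=3$ in rows 1, 2 and 7, the group $\Lambda$.

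(c) In row 8 with $n=3$, the four groups strictly between $\Lambda$ and $\Gamma^+$.

(d) If $M=\mathrm U_2(3)$ or $\mathrm{SO}_3(3)\cong S_4$, the groups $\Lambda$ and $\Gamma^{(2)}$. Indeed, $M$ has no quotient of order 3. So if it acts nontrivially on three points, it acts through $S_3$, and $\Delta$ acts trivially.

(e) If $M=\mathrm{SL}_2(3)$, the four subgroups of index 3 coming from $\Delta\times M^{\rm ab}\cong(\mathbb Z/3)^2$.

(f) If $M=\mathrm{SO}_3(7)$ or $\mathrm{SL}_2(7)$, the group $\Gamma^{(2)}$, and two further groups when $M=\mathrm{SL}_2(7)$. Indeed, a subgroup not containing $\Delta$ is the graph of a homomorphism to $\Delta$ from a subgroup of index 7 in $M$. The group $\mathrm{SO}_3(7)$ has no such subgroup. The group $\mathrm{SL}_2(7)$ has two conjugacy classes of them. They are binary octahedral and have no quotient of order 3, so the resulting groups lie in $\Lambda$.

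Row 9 with $n=21$ gives nothing.

**2.10. Proposition.** *In each of (c) and (e), exactly one of the four groups contains an elliptic element. All the other candidates act freely on $\Omega$.*

*Proof.* Parts of the argument adapt the torsion computations in the Addendum to [PY].

We use one local estimate. At a non-split place $w$, the stabilizer of a vertex in $U(k_w)$ preserves a chain of lattices $L\supset L'\supset\varpi L$, where $\varpi$ is a uniformizer of $\ell_w$. Its pro-unipotent radical acts trivially on both quotients. Hence an eigenvalue $\alpha$ of an element of this radical satisfies
$$|\alpha-1|^2\le|\varpi|. \tag{2.10.1}$$

Let $\gamma\in\Gamma^+$ be elliptic of prime order $m$.

*The case $m\ne3$.* Here $\gamma$ lifts to an element of order $m$ in $H(k)$, and $[\ell(\zeta_m):\ell]=3$. For the fields in the table this forces $m=7$ and $\sqrt{-7}\in\ell$. If there is a place of type un, then $P_w$ has no element of order 7, since $|\mathrm U_2(3)|=96$ and $|\mathrm U_2(5)|=720$. In case (f), (2.10.1) shows that $\gamma$ has nontrivial image in $M$, because $|\zeta_7-1|^3=|\sqrt{-7}|$. The candidates have images of order prime to 7. So no candidate contains $\gamma$.

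*The case $m=3$.* A lift $g\in U(k)$ has characteristic polynomial $X^3-c$, where $c=\det g$ is not a cube in $F$. Hence $\gamma\notin\Lambda$. By (2.6.1), we may take $c\in\mathcal O^1$. This settles all candidates contained in $\Lambda$. In (f), the image of $\gamma$ in $M$ has order 3, since the kernel of $\bar P_7\to M$ is pro-7. This settles $\Gamma^{(2)}$ in that case.

If $P_w$ has type un, then $g$ preserves a proper subspace of $L/\varpi L$. So $c$ is a cube in the residue field of $\ell_w$. In (c), this confines $\delta(\gamma)$ to the kernel of the surjection $\Delta\to\mathbb F_4^\times$, which is one of the four subgroups. An elliptic element does exist by (2.1.2). This proves the assertion for (c).

In (a), no such $\gamma$ exists, for the following reasons.

- In rows 1 and 2, $\bar P_2$ is a pro-2 group.
- In row 3, $u$ has order 6 modulo 5, so it is not a cube in $\mathbb F_{25}$.
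- In row 5, elements of $\mathcal O^1$ have valuation in $3\mathbb Z$, so they are cubes in $\mathbb Q_2$.
- In row 8, every element of a Borel subgroup of $\mathrm U_3(2)$ has a repeated eigenvalue, whereas $X^3-c$ is separable over $\mathbb F_4$.

In (d) and (e), replacing $\gamma$ by its inverse if necessary, we may assume $c=u$. We claim that $\gamma$ has nontrivial image in $M$. Otherwise $g$ is a scalar $z\in U_1(k_{w_0})$ times an element of the radical, and we can apply (2.10.1) to $\alpha/z$, where $\alpha^3=u$.

- In rows 3 and 9 this gives $u\equiv z^3\pmod 9$, hence $u^4\equiv1\pmod 9$. This contradicts $u^2+1=-\frac32u$.
- In row 4 it gives $u\equiv z^3\equiv\pm1\pmod3$. This contradicts $u\equiv1+t$.

So the image of $\gamma$ has order 3, and (d) is settled.

Finally consider (e). The claim just proved holds at every vertex fixed by $g$ in the tree at 3. An element of order 3 in $\mathrm{SL}_2(3)$ or $\mathrm{SO}_3(3)$ fixes exactly one of the four neighbouring vertices. Hence the fixed set of $g$ is a single edge.

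The polynomial $(X+1)^3-u$ is Eisenstein over $\ell_3$, so $E=\ell_3[g]$ is a field. The Hermitian form can be written $\mathrm{tr}_{E/\ell_3}(ax\bar y)$. Since the degree is odd, its discriminant determines $a$ modulo norms from $E$. Thus any two elements $g$ as above are conjugate in $U(\mathbb Q_3)$. A conjugating element preserves their unique fixed vertex of type sp. They therefore have the same nonzero image in $\Delta\times M^{\rm ab}$, and this image lies in exactly one of the four subgroups. Existence again follows from (2.1.2). ∎

**2.11. Theorem.** *For each $\ell\subset F$ in the table, the last column gives the number of $I(k)$-conjugacy classes of arithmetic subgroups $\Gamma\subset I(k)$ for which $X_\Gamma$ is a fake projective plane.*

*Proof.* Choose a minimal family $P$ normalized by $\Gamma$. By Proposition 2.4, $[\Gamma^+:\Gamma]=n$. So $\Gamma$ is one of the candidates in 2.9 that act freely. Conversely, all of those give fake projective planes, by (2.1.1).

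Each such group determines its family $P$. In rows 1, 2 and 8 it contains $\Lambda$, whose lift is dense in $\prod P_w$. In the other rows, two fixed points in a building would give a fixed segment, hence a non-maximal parahoric subgroup normalized by $\Gamma$. This is contrary to Proposition 2.4(b).

By (2.6.1), we may therefore count the $\Gamma^+$-classes for each choice of types and add. Row 3 gives $1+3$, $2\cdot2$ and $2$. Row 4 gives $2\cdot(2+3)$. The remaining entries are read off directly. ∎

## 3. The Shimura varieties

**3.1.** *Uniformization.* Let $k\subset\ell\subset F$ be as in 2.2, and fix an isomorphism $\bar F\cong\mathbb C$. In 3.1 and 3.2 we allow $I$ to be the projective unitary group of any central simple $\ell$-algebra of degree 3, split over $v$, with a positive involution of the second kind.

There is a cubic division algebra over $\ell$ with an involution of the second kind whose projective unitary group $G$ has the following properties:

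- it is anisotropic at $v$, and isomorphic to $I$ at the other finite places;
- it is $\mathrm{PU}(2,1)$ at the real place given by $k\subset\mathbb C$, and compact at the other real places.

Identify $G(\mathbb A^v)$ with $I(\mathbb A^v)$. For a compact open subgroup $K$ of this group, let $\mathrm{Sh}_K$ be the canonical model over $\ell$ of the Shimura variety of level $G(k_v)\times K$. Thus
$$\mathrm{Sh}_K(\mathbb C)=G(k)\backslash\big(\mathbb B\times I(\mathbb A^v)/K\big).$$
With the appropriate complex structure on $\mathbb B$, there are Hecke-equivariant isomorphisms
$$(\mathrm{Sh}_K\otimes_\ell F)^{\rm an}\cong I(k)\backslash\big(\Omega\times I(\mathbb A^v)/K\big). \tag{3.1.1}$$
This is [Va, Theorem 2.13]; see also [RZ, Theorem 6.50]. Those theorems concern unitary similitudes, and we have divided by the adelic centre and by the whole group at $v$. The Frobenius twist in them is given by an element at $v$, so it disappears in the quotient.

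**3.2.** *Proof of Proposition 2.4.* We use the following result of Prasad and Yeung [PY, 1.4–1.8, §§5, 9 and Addendum]. Let $\Pi^+\subset G(k)$ be the stabilizer of a coherent family of parahoric subgroups. If $\Pi^+$ contains the fundamental group of a fake projective plane, then $G$ is anisotropic at exactly one finite place, and the fields and types are those of 2.3. For each family in 2.3, the orbifold Euler number of $\Pi^+\backslash\mathbb B$ is $3/n$.

By (3.1.1), the component $X_{\Gamma^+}$ of $\mathrm{Sh}_{K_P}$ is $\Pi^+\backslash\mathbb B$, for a family of the same types as $P$. At a small level, normal in $K_P$, a component above it is
$$\Gamma'\backslash\Omega\cong\Pi'\backslash\mathbb B,$$
with $\Gamma'$ and $\Pi'$ torsion-free. This isomorphism is equivariant for $\Gamma^+/\Gamma'\cong\Pi^+/\Pi'$. Part (a) follows.

Now suppose $X_\Gamma$ is a fake projective plane. By Margulis' arithmeticity theorem [Ma, Chapter IX], $\Gamma$ is conjugate to an arithmetic subgroup of some $I(k)$ as in 3.1. Its image in $I(\mathbb A^v)$ is relatively compact, so it normalizes a coherent family. Let $P$ be any such family.

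Choose $\Gamma_0\subset\Gamma\cap\Gamma'$ normal and of finite index in $\Gamma^+$. The complex surface $X_{\Gamma_0}$ is étale over $\Pi'\backslash\mathbb B$. The lifts to $\mathbb B$ of its automorphisms in $\Gamma^+/\Gamma_0$ form the group $\Pi^+$. The lifts of those in $\Gamma/\Gamma_0$ form the fundamental group of $X_\Gamma$.

So the result of Prasad and Yeung applies, and the unique anisotropic finite place of $G$ is $v$. The algebra defining $I$ is therefore split everywhere, hence is a matrix algebra. All definite ternary Hermitian forms over $\ell$ are similar, so $I$ is the group of 2.2. ∎

**3.3.** *Level structures.* Let $\Gamma$ be a group of Theorem 2.11. The quotient of $K_P$ by the image of $\prod P_w$ is a product of groups of order 3. The group $\Delta$ embeds in this quotient, since an element of $\ell$ that is a cube at almost all places is a cube.

Choose a continuous retraction onto $\Delta$. Together with reduction at $w_0$, it gives a homomorphism $K_P\to\Delta\times M$ extending the surjection from $\Gamma^+$. Let $K$ be the inverse image of the subgroup that defines $\Gamma$. Then $\Gamma^+K=K_P$, and (2.6.1) gives
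$$I(k)\cap K=\Gamma,\qquad I(k)K=I(\mathbb A^v). \tag{3.3.1}$$

**3.4. Theorem.** *Let $F$ be a finite extension of $\mathbb Q_p$, and consider the lattices $\Gamma\subset\mathrm{PGL}_3(F)$, with or without torsion, for which $X_\Gamma$ is a fake projective plane.*

*(a) They exist only for the seven fields listed in the Introduction, and the numbers of conjugacy classes are those given there, 43 in all. They are the groups of 2.9 that act freely.*

*(b) For each of them, the Shimura variety $\mathrm{Sh}_K$ of 3.3 is geometrically connected, and*
$$\mathrm{Sh}_K\otimes_\ell F\cong X_\Gamma.$$
*In particular, $X_\Gamma$ is defined over $\ell$.*

*(c) Non-conjugate lattices give surfaces that are not isomorphic over $\bar F$.*

*Proof.* (a) The commensurator of $\Gamma$ in $\mathrm{PGL}_3(F)$ is $I(k)$. It determines the subfield $\ell\subset F$, which is generated by the numbers $(\mathrm{tr}\,g)^3/\det g$ for $g\in U(k)$. Hence the conjugacy classes are counted by summing Theorem 2.11 over the subfields $\ell\subset F$.

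Outside row 7 the field $\ell$ is Galois over $\mathbb Q$, so there is one such subfield. In row 7 there are two, generated by the square roots of $-7\pm4\sqrt2$. Both radicands are squares in $\mathbb Q_2(\sqrt2)$. The two fields differ because the product of the radicands is 17, which is not a square in $\ell$. The last column of 2.3 sums to 41, so the total is 43.

(b) Combine (3.1.1) and (3.3.1).

(c) An isomorphism $X_\Gamma\cong X_{\Gamma'}$ lifts over $\mathbb C$ to an automorphism of $\mathbb B$ conjugating the fundamental groups. Their commensurators determine $\ell\subset\mathbb C$ as in (a). So both surfaces belong to the same group $G$, and the automorphism lies in $G(k)$.

The graph of the isomorphism is then a component of a Hecke correspondence. By (3.1.1), it is also the image of the graph of some $\gamma\in I(k)$ acting on $\Omega$. It has degree one over both surfaces, so $\gamma\Gamma\gamma^{-1}=\Gamma'$. ∎

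**3.5. Corollary.** *A lattice in $\mathrm{PGL}_3(\mathbb Q_p)$ uniformizing a fake projective plane exists exactly for $p=2,3,5$. The two CMSZ planes are geometrically connected Shimura varieties over $\mathbb Q(\sqrt{-15})$.* ∎

**3.6. Remark.** The groups $\Gamma_1,\dots,\Gamma_4$ of [KO] are an instance of 2.9(e). The group $\Gamma_3$ contains their element $\rho$, which is elliptic because $\rho^3$ is a uniformizer. Hence $\Gamma_4$, although it has torsion, also uniformizes a fake projective plane.

## 4. Appendix: Proof of Lemma 2.5

**4.1.** For Hermitian forms in at least four variables, the corresponding statement is due to Rapinchuk and Tomanov; see the survey [PR3]. We know of no reference for three variables.

As in the work of Platonov–Rapinchuk and Lubotzky [PlR2], [Lu], a nontrivial congruence kernel produces very large finite quotients. We rule them out by a lattice point count in the manner of [SX]. The decisive gain comes from the observation of Erdős and Murty [EM] that multiplicative orders usually exceed the square root of the modulus.

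Let $\hat H$ be the arithmetic completion of $H(k)$ relative to $H(R)$. Let $C$ be the kernel of $\pi:\hat H\to H(\mathbb A^v)$. We must prove $C=1$. We use two known facts.

(4.1.1) *$C$ has no nontrivial $\hat H$-invariant continuous character.* Indeed, $H(k)$ has no proper noncentral normal subgroup [PlR1, Chapter 9], and the metaplectic kernel vanishes because $H$ is isotropic at $v$ [PR1]. See [PR3, §§3–4].

(4.1.2) *Let $\Sigma$ contain almost all places that split completely in some finite Galois extension of $k$. Then the congruence kernel becomes trivial after also inverting the places in $\Sigma$* [PR2, Theorem B].

Suppose $C\ne1$. Choose a maximal open normal subgroup $N\subset C$, and put $\Phi=C/N$. Take a small open subgroup $N_1$ of $\hat H$, normalized by $C$, with $N_1\cap C\subset N$. Then $C\to\Phi$ extends to $N_1C$, trivially on $N_1$. So it extends to a homomorphism
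$$f:\pi^{-1}(K)\to\Phi,$$
where $K$ is the closure of a principal congruence subgroup $\Theta\subset H(R)$. The stabilizer $Y\subset H(\mathbb A^v)$ of $N$ under conjugation contains $K$.

**4.2. Claim.** *There are infinitely many places $w$, split completely in the Hilbert class field of $\ell$, with $H(k_w)\not\subset Y$.*

*Proof.* Otherwise $Y$ contains the restricted product $H_\Sigma$ of the groups $H(k_w)$ over a set $\Sigma$ as in (4.1.2). This subgroup is normal, so it stabilizes all conjugates of $N$.

Let $E$ and $C'$ be the quotients of $\hat H$ and $C$ by the intersection of these conjugates. Let $E_\Sigma\subset E$ be the inverse image of $H_\Sigma$. Since $H_\Sigma$ has no nontrivial finite continuous quotient, $E_\Sigma$ acts by inner automorphisms on the quotient of $C$ by each conjugate of $N$.

We construct a closed normal subgroup $Z\subset E$ that maps onto $H_\Sigma$ and does not contain $C'$.

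- If $\Phi$ is nonabelian, $C'$ is a product of copies of $\Phi$. Take for $Z$ its centralizer in $E_\Sigma$.
- If $\Phi$ is abelian, $C'$ is central in $E_\Sigma$. Take for $Z$ the closure of $[E_\Sigma,E_\Sigma]$. If $x\in E$ has trivial components at $\Sigma$, then $y\mapsto[x,y]$ is a homomorphism $E_\Sigma\to C'$, so it kills $Z$. Thus $Z\cap C'$ is central in $E$. By (4.1.1), $Z\not\supset C'$.

Now $E/Z$ is an extension of $H(\mathbb A^v)/H_\Sigma$ by a nontrivial profinite group, and $H(k)$ is dense in it. A compact open subgroup not containing the kernel meets $H(k)$ in a noncongruence arithmetic subgroup. This contradicts (4.1.2). ∎

**4.3. Claim.** *There are finite quotients $Q$ of $\Theta$, with $|Q|\to\infty$, in which each fixed $\sigma\in\Theta$ of infinite order has a centralizer of order $|Q|^{o(1)}$.*

*Proof.* Take a large place $w$ as in 4.2, with residue field $\mathbb F_q$. Let $\varpi$ generate a prime of $\ell$ over $w$, and put
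$$a=\mathrm{diag}(\varpi/\bar\varpi,1,1),\qquad K'=aKa^{-1}.$$
The groups $K$ and $K'$ differ only at $w$, where they are adjacent maximal parahoric subgroups of $\mathrm{SL}_3(k_w)$. These two subgroups generate $\mathrm{SL}_3(k_w)$, and $K\cap K'$ is maximal in $K'$. Hence $Y\cap K'=K\cap K'$.

The coset space $\mathcal P=K'/(K\cap K')$ is a projective plane over $\mathbb F_q$. Inducing $f$ gives a homomorphism
$$\rho:\pi^{-1}(K')\to\Phi^{\mathcal P}\rtimes\mathrm{PSL}_3(\mathbb F_q).$$
Its coordinates on $C$ have pairwise distinct kernels.

If $\Phi$ is nonabelian, it follows that $\rho(C)=\Phi^{\mathcal P}$. If $\Phi=\mathbb Z/r$, the coordinates span a nontrivial $\mathbb F_r$-representation of $\mathrm{SL}_3(\mathbb F_q)$, and we may assume $r\nmid q$. A group $\mathbb F_q^2$ of transvections acts nontrivially on this representation, and the nontrivial characters of $\mathbb F_q^2$ are all conjugate. So the dimension is at least $q^2-1$.

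In both cases $Q=\rho(a\Theta a^{-1})$ contains $\rho(C)$, by density. Hence $|Q|\ge|\Phi|^{q^2-1}$.

The group $\Theta$ acts on $\mathcal P$ through reduction at $w$. Fix $J$. For large $w$, each of $\sigma,\dots,\sigma^J$ fixes at most $q+2$ points. So $\sigma$ has at most
$$J(q+2)+(q^2+q+1)/J$$
cycles. An element of $\Phi^{\mathcal P}$ commuting with $\sigma$ is determined by one coordinate on each cycle. Since $J$ is arbitrary, the centralizer has order at most $q^8|\Phi|^{o(q^2)}$. ∎

**4.4.** *Counting in cosets.* Let $L$ be a lattice in $\mathrm{SL}_d(F)$, and $L'\subset L$ a subgroup of finite index. Let $B$ be a compact set, bi-invariant under $K_0=\mathrm{SL}_d(\mathcal O_F)$, and give $K_0$ volume 1. Suppose that $\xi$ bounds the matrix coefficients of $K_0$-fixed unit vectors orthogonal to the constants in $L^2(L'\backslash\mathrm{SL}_d(F))$. Then, for $\gamma\in L$,
$$|L'\gamma\cap B|=\frac{\mathrm{vol}\,B}{\mathrm{covol}\,L'}+O\Big(|L\cap K_0|\int_B\xi\Big). \tag{4.4.1}$$
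Indeed, periodize the characteristic functions of $\gamma K_0$ and $K_0$. Each has integral 1 and squared norm at most $|L\cap K_0|$. The integral of their matrix coefficient over $B$ is the left side.

Let $B_T\subset\mathrm{SL}_3(F)$ be the set where all entries of $g$ and $g^{-1}$ have normalized absolute value at most $T$. The double coset of $\mathrm{diag}(a_1,a_2,a_3)$, with $|a_1|\ge|a_2|\ge|a_3|$, has volume $\asymp|a_1/a_3|^2$. By [Oh, Theorem 1.1], we may take $\xi\ll_\varepsilon|a_1/a_3|^{-1/2+\varepsilon}$ on it. Hence, uniformly in $\Theta'$ and $\gamma$,
$$|\Theta'\gamma\cap B_T|\ll_\varepsilon T^4/[\Theta:\Theta']+T^{3+\varepsilon}. \tag{4.4.2}$$

For a vector $x$, let $\Theta_x$ be the stabilizer in $\Theta$ of the line $\ell x$. Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis, and put $z=\mathbf e_1+\mathbf e_2$. We shall prove that, for some $\beta>0$,
$$|\Theta_{\mathbf e_1}\Theta_{\mathbf e_2}\Theta_z\cap B_T|\gg T^{3+\beta}. \tag{4.4.3}$$

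**4.5.** *A family of moduli.* Let $\Xi_T$ be the set of $g\in\Theta\cap B_T$ that fix $\mathbf e_2$. For such $g$, write
$$g\mathbf e_1=a\mathbf e_1+b\mathbf e_3,\qquad d=d(g)=1+b\bar b=2-a\bar a\in R.$$
The real conjugates of $d$ lie in $[1,2]$, and the ideal $dR$ has norm $\mathrm Nd\asymp|d|_v\ll T^2$. Probabilities below refer to a uniformly chosen $g\in\Xi_T$.

The stabilizer of $\mathbf e_2$ in $\Theta$ is a congruence lattice in $\mathrm{SL}_2(F)$. By property $(\tau)$ [Cl], its principal congruence subgroups admit a common bound $\xi(g)\ll\|g\|^{-\theta_0}$ with $\theta_0>0$. So (4.4.1) gives $|\Xi_T|\asymp T^2$, and equidistribution in residue classes with error $O(T^{-\theta_0})$.

Modulo a prime $\mathfrak q$ of large norm $q$, the equations $b\bar b=-1$ and $a\bar a=2$ have $(q\pm1)^2$ solutions, in a group of order $q^3-q$. Thus there is $\theta>0$ such that, outside a fixed finite set of primes,
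$$\mathrm{Prob}(\mathfrak q\mid d)\asymp1/\mathrm N\mathfrak q\qquad\text{for }\mathrm N\mathfrak q\le T^\theta. \tag{4.5.1}$$

Each value of $d$ is taken $O(T^\varepsilon)$ times. To see this, note that the divisor bound leaves $O(T^\varepsilon)$ choices for the fractional ideals of $\ell$ generated by $a$ and $b$, whose valuations over $v$ are $O(\log T)$. These ideals and $d$ determine $a$ and $b$ up to roots of unity.

An ideal $\mathfrak a\subset R$ has $O(y/\mathrm N\mathfrak a)$ nonzero elements with bounded real conjugates and $|\cdot|_v\le y$. Hence
$$\mathrm{Prob}(\mathfrak a\mid d)\ll T^\varepsilon/\mathrm N\mathfrak a,\qquad \mathrm{Prob}(\mathrm Nd\le y)\ll yT^{\varepsilon-2}. \tag{4.5.2}$$

Fix a unit $\lambda\in\mathcal O$ of norm one and infinite order. Let $\omega(\mathfrak a)$ be the order of $\lambda^3$ modulo $\mathfrak a\mathcal O$.

**4.6. Claim.** *For some $\beta_1>0$, the mean of $\omega(d(g))$ over $\Xi_T$ is $\gg T^{1+\beta_1}$.*

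*Proof.* For unramified $\mathfrak q$, the order $\omega(\mathfrak q)$ divides $\mathrm N\mathfrak q\pm1$. Since $\lambda^{3j}-1$ has $O(j)$ prime factors, only $O(y^2)$ primes have $\omega(\mathfrak q)\le y$.

By [Fo, Theorems 1 and 6], for small $\tau>0$ and large $x$, only $O(\tau^{0.08}x/\log x)$ rational primes $r\le x$ have a divisor of $r-1$ in $(x^{1/2-\tau},x^{1/2+\tau}]$. Apply this to the primes that split completely in $\ell$, and fix $\tau$ small enough. Call $\mathfrak q$ *good* if $\omega(\mathfrak q)\ge\mathrm N\mathfrak q^{1/2+\tau}$. We find $\gg x/\log x$ good primes with norm in $(x/2,x]$.

Fix $0<\eta<\theta/2$ and a small $\kappa>0$. Let $\mathcal D$ be the set of primes dividing $d$ with norm greater than $T^\eta$. It has at most $3/\eta$ elements. With probability $1-o(1)$, the following hold:

(i) $\prod_{\mathfrak q\mid d}\mathrm N\mathfrak q\ge T^{2-2\kappa}$;

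(ii) $\omega(\mathfrak q)\ge\mathrm N\mathfrak q^{1/2-\kappa}$ for all $\mathfrak q\in\mathcal D$;

(iii) $\gcd(\omega(\mathfrak q),\omega(\mathfrak q'))\le T^\kappa$ for all distinct $\mathfrak q,\mathfrak q'\in\mathcal D$.

Each follows from (4.5.2), with $\varepsilon$ small enough. If (i) fails, then $\mathrm Nd\le T^{2-\kappa}$, or $\mathfrak b^2\mid d$ for some $\mathfrak b$ with $\mathrm N\mathfrak b\ge T^{\kappa/2}$. This has probability $O(T^{\varepsilon-\kappa/2})$. The reciprocal norms of the primes violating (ii) sum to $O(T^{-2\eta\kappa})$. The probability that (iii) fails is
$$\ll T^\varepsilon\sum_{m>T^\kappa}\Big(\sum_{\substack{\mathrm N\mathfrak q\ll T^2\\ \mathrm N\mathfrak q\equiv\pm1\ (m)}}\frac1{\mathrm N\mathfrak q}\Big)^2\ll T^{\varepsilon-\kappa}\log^2T.$$

The order $\omega(d)$ is a multiple of each $\omega(\mathfrak q)$ with $\mathfrak q\in\mathcal D$. Under (i)–(iii), we therefore have
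$$\log\omega(d)\ge(1-O_\eta(\kappa))\log T-\frac12\sum_{\substack{\mathfrak q\mid d\\ \mathrm N\mathfrak q\le T^\eta}}\log\mathrm N\mathfrak q+\tau\sum_{\substack{\mathfrak q\mid d,\ \mathfrak q\text{ good}\\ T^{\theta/2}<\mathrm N\mathfrak q\le T^\theta}}\log\mathrm N\mathfrak q .$$
The right side is always $O(\log T)$, so the exceptional elements affect its mean by $o(\log T)$. By (4.5.1), the first sum has mean $O(\eta\log T+1)$. The second has mean $\gg\log T$, with a constant independent of $\eta$.

Choose $\eta$ small, and then $\kappa$ small. The mean of $\log\omega(d)$ is then at least $(1+\beta_1)\log T$ for large $T$. Jensen's inequality finishes the proof. ∎

**4.7. Claim.** *There is a constant $A$ such that, for all $g\in\Xi_T$,*
$$|\Theta_{\mathbf e_1}g\Theta_z\cap B_{AT}|\gg\omega(d(g)).$$

*Proof.* If $a=0$, then $d=2$ and the assertion is trivial. Assume $a\ne0$.

For $\mu\in U_1(k)$, let $m(\mu)$ act by $\mu$ on the plane spanned by $\mathbf e_1$ and $gz$, and by $\mu^{-2}$ on its orthogonal complement. Since $\mathbf e_1$ and $gz$ are not orthogonal, the $m(\mu)$ are exactly the elements of $H(k)$ preserving both of their lines. The $(2,2)$ entry of $m(\mu)$ is
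$$\mu^{-2}+(\mu-\mu^{-2})/d.$$
Hence, if $m(\mu)\in\Theta$, then $\mu$ is a unit and $\mu^3\equiv1\pmod d$.

The stabilizer of a line in $H$ is a $k$-anisotropic reductive group. So $\Theta_{\mathbf e_1}$ and $\Theta_z$ are cocompact in the $F$-points of the respective stabilizers. We may thus write
$$m(\lambda^j)=\alpha_jc_j,\qquad g^{-1}m(\lambda^j)g=\alpha'_jc'_j,$$
with $\alpha_j\in\Theta_{\mathbf e_1}$ and $\alpha'_j\in\Theta_z$, and with $c_j,c'_j$ in a fixed compact set. Then
$$g_j:=\alpha_j^{-1}g\alpha'_j=c_j\,g\,{c'_j}^{-1}\in B_{AT}.$$

Suppose $g_i=g_j$. Then $\alpha_j\alpha_i^{-1}$ preserves both lines, so it equals some $m(\mu)\in\Theta$. It follows that
$$m(\lambda^{j-i}\mu^{-1})=c_i^{-1}c_j.$$
Thus the norm-one unit $\nu=\lambda^{j-i}\mu^{-1}$ has bounded valuation over $v$. It therefore lies in a finite set independent of $g$. Also $\lambda^{3(j-i)}\equiv\nu^3\pmod d$. So each element occurs boundedly often among the $g_j$ with $0\le j<\omega(d)$. ∎

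**4.8.** *End of the proof.* The norm of the Hermitian product of $\mathbf e_1$ and $gz$ is $a\bar a=2-d$. It depends only on the double coset $\Theta_{\mathbf e_1}g\Theta_z$. Thus different values of $d$ give disjoint double cosets. Each value occurs $O(T^\varepsilon)$ times, so Claims 4.6 and 4.7 give (4.4.3) for any $\beta<\beta_1$.

For each vector $x\ne0$, the group $\Theta_x$ centralizes an element of $\Theta$ of infinite order. One can take a suitable power of the element acting by $\lambda^{-2}$ on $x$ and by $\lambda$ on $x^\perp$. By Claim 4.3, the image of $\Theta_{\mathbf e_1}\Theta_{\mathbf e_2}\Theta_z$ in $Q$ has $|Q|^{o(1)}$ elements.

Take $T=|Q|$, and apply (4.4.2) to the kernel of $\Theta\to Q$. We obtain
$$T^{3+\beta}\ll|\Theta_{\mathbf e_1}\Theta_{\mathbf e_2}\Theta_z\cap B_T|\ll T^{3+\varepsilon+o(1)}.$$
This is impossible for $\varepsilon<\beta$. Hence $C=1$. ∎
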